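\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{The $5$-Point Energy Problem for All Power Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}
\def\R{\mathbb{R}}
\def\E{{\cal E}}

\begin{document}
\maketitle
\begin{abstract}
We determine the configurations of $5$ points on the sphere that
minimize the $1/r^s$ potential, for every $s>0$. The minimizer is the
triangular bi-pyramid below one critical exponent, and it is a pyramid
with square base for all exponents above it. This proves the conjecture
of Melnyk, Knop and Smith on the whole half-line. It was previously known
for $s<15+25/512$, by computer-assisted work of Schwartz.
Our proof needs no computer. Its main step shows that every local
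minimizer, for a wide class of potentials, has two perpendicular
planes of symmetry.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $P=\{p_0,\dots,p_4\}$ consist of $5$ distinct points of the unit
sphere $S^2\subset\R^3$. For $s>0$, the {\it $s$-energy\/} of $P$ is
\begin{equation}
\sum_{i<j}\|p_i-p_j\|^{-s}.
\end{equation}
For $s=0$ we use the potential $-\log r$ in place of $r^{-s}$, and for
$s<0$ one uses $-r^{-s}$. Minimizing the $1$-energy is the
$5$-electron case of Thomson's problem [{\bf Th}].

Two kinds of configuration compete. The {\it triangular bi-pyramid\/}
(TBP) consists of the two poles and an equilateral triangle on the
equator. A {\it square pyramid\/} consists of the north pole and a square
on a circle of latitude. The numerical work of Melnyk, Knop and Smith
[{\bf MKS}] in 1977 led to the following conjecture; see
[{\bf L}, \S 1.4] for this formulation. There is an exponent
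$s_*\approx 15.048$ such that the TBP is optimal for $0<s\le s_*$
and a square pyramid is optimal for all $s\ge s_*$.
These are the main earlier results.
\begin{itemize}
\item Dragnev, Legg and Townsend [{\bf DLT}] proved that the TBP is optimal
for $s=0$. Dragnev and Musin [{\bf DM}] classified the critical
configurations and local minimizers of the logarithmic energy, for $d+2$
points on $S^{d-1}$.
\item Computer-assisted proofs that the TBP is optimal were given by
Hou and Shao [{\bf HS}] for $s=-1$ and by Schwartz [{\bf S1}] for $s=1,2$.
Tumanov [{\bf Tu}] treated the potential $(4-r^2)^2$.
\item Bondarenko, Hardin and Saff [{\bf BHS}] showed that as $s\to\infty$
the minimizers converge, up to isometry, to the square pyramid with
base on the equator. This does not identify the minimizer for any finite $s$.
\item The strongest result is Schwartz's computer-assisted theorem
[{\bf S2}], [{\bf S3}]. There is an exponent in $(15,15+\frac{25}{512})$
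such that the TBP is the unique minimizer for all smaller nonzero $s>-2$,
and a square pyramid is the unique minimizer from that exponent
(exclusive) up to $15+\frac{25}{512}$.
\end{itemize}
As far as we know, the minimizer had not been determined for any larger
exponent. For $8$ points, Kryvonos, Liehr and Taylor [{\bf KLT}] have
recently handled all $s>-2$, with computer assistance.

\subsection{Results}

Throughout the paper we set
$$n=1+s/2.$$
For $s\ge0$, let $h\in(0,1/2)$ be the unique solution of
\begin{equation}\label{hdef}
(1-h)^n=2h(1+2^{-n}),
\end{equation}
and let $\Pi_s$ be the square pyramid with base at height $-h$.
Configurations are always considered up to isometry and relabeling.

\begin{theorem}\label{main}
There is a unique $s_*>0$ at which the TBP and $\Pi_{s_*}$ have the same
energy. It lies in $(12,16)$, and the following holds.
\begin{enumerate}
\item For $0\le s<s_*$, the TBP is the unique minimizer of the $s$-energy.
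\item For $s=s_*$, the minimizers are exactly the TBP and $\Pi_s$.
\item For every $s>s_*$, the pyramid $\Pi_s$ is the unique minimizer.
\end{enumerate}
\end{theorem}

The new range is $s\ge 15+\frac{25}{512}$. Our proof does not use the
results listed above, so it also gives a computer-free solution of the
$5$-electron problem. Of course $s_*$ agrees with Schwartz's
exponent. We do not treat $-2<s<0$, which [{\bf S3}] settles.

We deduce Theorem \ref{main} from a statement about local minimizers.

\begin{theorem}\label{local}
For every $s\ge0$, each local minimizer of the $s$-energy is the TBP
or $\Pi_s$. For $0\le s\le12$, the TBP is the only local minimizer.
\end{theorem}

One might hope that the TBP or a square pyramid is optimal for
every completely monotonic function of the squared distance. This is false.
(The analogous statement for $8$ points is disproved in [{\bf KLT}].)

\begin{theorem}\label{counter}
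For some positive combination of two power laws, neither the TBP nor
any square pyramid is a minimizer.
\end{theorem}

\subsection{Outline of the Proof}

Call two points of a configuration {\it twins\/} if each of the other three
points is equidistant from them. We show that in a local minimizer, a point
which is the nearest neighbor of two different points must have a twin.
Since $5$ is odd, twins must then exist. A second application of the same
argument gives a second pair of twins. This reduces the problem
from $7$ parameters to $2$, for all exponents at once.

The $2$-parameter family contains the TBP and the square pyramids. For some
exponents it has other critical points too, and we show that these are
never local minimizers. Finally, we show that the energies of the TBP and
$\Pi_s$ cross exactly once. The proof is laid out in \S\ref{broad}, and
\S\S\ref{symm}--\ref{transition} supply the details.

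Several ingredients have precedents. Mirror-related points, and rank
arguments applied to the force equations, are used for the logarithmic
potential in [{\bf DLT}] and [{\bf DM}]. The stress matrix is a standard tool
of rigidity theory [{\bf C}]. The $2$-parameter family appears in
[{\bf S3}], where it is reached by a symmetrization valid on a small
domain. Bifurcations of the critical configurations are
studied in [{\bf BC}].

\subsection{Computational Issues}

The only numerical input is a short list of values of elementary functions
at specified points. Each can be checked with a pocket calculator.
The less immediate ones are tabulated in \S\ref{numbers}.

\section{Proof in Broad Strokes}\label{broad}

\subsection{Two Planes of Symmetry}

Write $t_{ij}=p_i\cdot p_j$ and $D_{ij}=1-t_{ij}=\|p_i-p_j\|^2/2$.
Given a smooth function $f$ on $[-1,1)$, define
\begin{equation}
\E(P)=\sum_{i<j}f(t_{ij});\qquad \omega=f';\qquad g(t)=(1-t)\omega(t).
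\end{equation}
We call $f$ {\it admissible\/} if $g$ is positive, nondecreasing and convex.
In this case $\omega=g/(1-t)$ is positive and convex, and $\omega'>0$.
Up to a positive factor and an additive constant, the $s$-energy
corresponds to
\begin{equation}\label{riesz}
\omega(t)=(1-t)^{-n}.
\end{equation}
This is admissible for all $n\ge1$, that is, for all $s\ge0$.

For $x,y\in(-1,1)$, let $P(x,y)$ be the configuration
\begin{equation}
(0,0,1);\qquad (\pm\sqrt{1-x^2},0,-x);\qquad (0,\pm\sqrt{1-y^2},-y).
\end{equation}
The TBP is $P(0,1/2)$, and the square pyramids are the $P(x,x)$.

\begin{theorem}[Symmetry]\label{symmetry}
If $f$ is admissible, then every local minimizer of $\E$ is $P(x,y)$ for some
$0\le x\le y<1$.
\end{theorem}

We prove this in \S\ref{symm}. Outside of \S\ref{symm} and \S\ref{sum},
we assume (\ref{riesz}).

\subsection{The Valley}

The energy of $P(x,y)$ is
$$\E(x,y)=2f(-x)+2f(-y)+4f(xy)+f(2x^2-1)+f(2y^2-1).$$
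Set $\mu(t)=2t(2-2t)^{-n}$ and $\chi=1-\mu$. For $t\in[0,1)$, we have
$\chi(t)>0$ exactly when $t<1/2$. Differentiating gives
\begin{equation}\label{grad}
\tfrac12\,\partial_x\E=2y(1-xy)^{-n}-(1+x)^{-n}\chi(x),
\end{equation}
and symmetrically for $\partial_y\E$. So a critical point with $x=0$ is the
TBP, and a critical point with $x,y>0$ lies in $(0,1/2)^2$.

A dot over a function of one variable $t$ denotes $t\,d/dt$. On $(0,1/2)$ define
\begin{equation}
\nu=\frac{\mu}{\chi};\qquad \beta=\frac t{1-t};\qquad G=\frac t{1+t};\qquad
\kappa=-\frac{\dot\chi}{\chi}=\nu(1+n\beta);
\end{equation}
\begin{equation}
\psi=t(1+t)^{-n}\chi;\qquad \xi=1-\frac{\dot\psi}{\psi}=nG+\kappa .
\end{equation}
The function $\xi$ is positive and strictly increasing.
For $(x,y)\in(0,1/2)^2$ define
$$w=xy;\qquad c=2w(1-w)^{-n};\qquad L=\frac{nw}{1-w};\qquad M=1+L;$$
\begin{equation}
a=\xi(x)+L;\qquad b=\xi(y)+L;\qquad \sigma=M/a .
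\end{equation}
By (\ref{grad}), the critical points are the solutions of
$\psi(x)=\psi(y)=c$. At such a point, the Hessian of $\E$ in the
coordinates $(\log x,\log y)$ is
$$2c\begin{pmatrix}a&M\\ M&b\end{pmatrix}.$$
We call any point of $(0,1/2)^2$ {\it stable\/} if $ab\ge M^2$.
Local minimizers in $(0,1/2)^2$ are stable.

The single equation $\psi(x)=c$ reads
\begin{equation}\label{valley}
2y=\chi(x)\Big(\frac{1-xy}{1+x}\Big)^n .
\end{equation}
The right side decreases from $1$ to $0$ as $x$ goes from $0$ to $1/2$.
So (\ref{valley}) defines a smooth function $x(y)$ on $(0,1/2)$, and implicit
differentiation gives
\begin{equation}\label{slope}
\frac{d\log x}{d\log y}=-\sigma .
\end{equation}
This decreasing function has the fixed point $h$ from (\ref{hdef}).
We call the curve
$$\{(x(y),y):\ h\le y<1/2\}$$
the {\it valley\/}. It satisfies $x\le h\le y$, it begins at the critical point
$(h,h)$ representing $\Pi_s$, and it contains every critical point with
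$0<x\le y$. Along the valley, define the following functions of $y$:
\begin{equation}
\rho=\log\frac{\psi(y)}{c};\qquad
T=\dot\rho=1-\xi(y)-M(1-\sigma)=\frac{M^2}{a}-b.
\end{equation}
The critical points on the valley are the zeros of $\rho$, and the stable
points are those where $T\le0$.

\subsection{The Main Lemmas}

We prove the next two results in \S\ref{small} and \S\ref{large}.

\begin{lemma}[Instability]\label{unstable}
If $1\le n\le7$, then no point of the valley is stable.
\end{lemma}

\begin{lemma}[Crossing]\label{crossing}
If $n\ge7$, then $\dot T(y)>0$ at every $y\in(h,1/2)$ where $T(y)=0$.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{local}:}
Consider a local minimizer other than the TBP. By Theorem \ref{symmetry},
it is $P(x,y)$ for some point of the valley with $\rho(y)=0$ and $T(y)\le0$.
Lemma \ref{unstable} gives $n>7$, that is, $s>12$.

Suppose $y>h$. By Lemma \ref{crossing}, once $T$ is nonnegative at a point
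of $(h,1/2)$, it is positive at all later points. Hence $T<0$ on $(h,y)$.
But then $\rho(y)<\rho(h)=0$, a contradiction. So $y=h$, and the
configuration is $\Pi_s$.

A global minimizer exists because $f(t)\to\infty$ as $t\to1$.
For $s\le 12$ it can only be the TBP.
\endproof

\section{The Symmetry Theorem}\label{symm}

In this chapter $f$ is admissible and $P$ is a local minimizer.

\subsection{The Stress Matrix}

Let $\omega_{ij}=\omega(t_{ij})$ and $\lambda_i=-\sum_{j\ne i}\omega_{ij}t_{ij}$.
The {\it stress matrix\/} $\Omega$ is the symmetric $5\times5$ matrix with
off-diagonal entries $\omega_{ij}$ and diagonal entries $\lambda_i$.
Since $P$ is critical,
\begin{equation}\label{force}
\sum_m\Omega_{jm}\,p_m=0\qquad\mbox{for all } j.
\end{equation}

Let $u$ be a unit vector, and let $z\in\R^5$ satisfy $z_j=0$ unless
$p_j\perp u$. Move each $p_j$ along the curve
$r\mapsto\sqrt{1-r^2z_j^2}\;p_j+rz_ju$. Then $t_{jm}$ becomes
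$$t_{jm}+r(z_j\,u\cdot p_m+z_m\,u\cdot p_j)
+r^2\Big(z_jz_m-\tfrac12t_{jm}(z_j^2+z_m^2)\Big)+O(r^3).$$
The second derivative of the energy at $r=0$ is nonnegative, so
\begin{equation}\label{second}
z^T\Omega z+\sum_{j<m}\omega'(t_{jm})\,(z_j\,u\cdot p_m+z_m\,u\cdot p_j)^2\ge0 .
\end{equation}

\begin{lemma}\label{index}
$\Omega$ has at most one negative eigenvalue, counted with multiplicity.
\end{lemma}

\startproof
If $P$ lies in a plane through the origin, take $u$ normal to this plane.
Then (\ref{second}) says that $\Omega$ is positive semidefinite.
Otherwise, (\ref{force}) shows that $\Omega$ has rank at most $2$.
The sum of all entries of $\Omega$ is $\sum_{i\ne j}\omega_{ij}D_{ij}>0$,
so at least one eigenvalue is positive.
\endproof

\subsection{A Matrix for Each Pair}

We write $\omega[t,t']$ for the divided difference
$(\omega(t)-\omega(t'))/(t-t')$, with $\omega[t,t]=\omega'(t)$.
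It is positive and nondecreasing in each variable. We define $g[t,t']$
in the same way.

Fix $i\ne k$. Define a vector $d^{ik}$ and a symmetric matrix $N^{ik}$,
both indexed by the three remaining indices, as follows:
\begin{equation}
d^{ik}_j=t_{ij}-t_{kj};\qquad
N^{ik}_{jj}=\lambda_j+D_{ik}\,\omega[t_{ij},t_{kj}];\qquad
N^{ik}_{jm}=\omega_{jm}\quad(j\ne m).
\end{equation}
The points $p_i$ and $p_k$ are twins exactly when $d^{ik}=0$.

\begin{lemma}\label{psd}
$N^{ik}$ is positive semidefinite, and $N^{ik}d^{ik}=0$.
If $p_i,p_k$ are not twins, then $d^{ik}$ has both a positive and a negative entry.
\end{lemma}

\startproof
For $j\ne i,k$, take the inner product of (\ref{force}) with $p_i-p_k$.
This gives
$$\sum_{m\ne i,k}\Omega_{jm}d^{ik}_m+D_{ik}(\omega_{ij}-\omega_{kj})=0,$$
which is the equation $N^{ik}d^{ik}=0$.

Suppose $p_i,p_k$ are twins, and let $u=(p_i-p_k)/\|p_i-p_k\|$. The other three
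points are perpendicular to $u$, and $(u\cdot p_i)^2=(u\cdot p_k)^2=D_{ik}/2$.
Then (\ref{second}) says precisely that $N^{ik}$ is positive semidefinite.

Suppose they are not twins. Then $N^{ik}$ has the eigenvalue $0$.
It is a principal submatrix of $\Omega$ plus a positive diagonal matrix, so
by Lemma \ref{index} it is positive definite on some $2$-dimensional subspace.
Hence its other two eigenvalues are positive, and it is again positive semidefinite.
Its off-diagonal entries are positive, so its diagonal entries are too.
A nonzero null vector of a matrix with positive entries has entries of both signs.
\endproof

\subsection{The Comparison Lemma}

The next result holds for any labeling of the points.

\begin{lemma}[Comparison]\label{compare}
Suppose that $t_{0j}\ge t_{1j}$ and $t_{0j}\ge t_{2j}$ for $j=3,4$.
Then $p_0$ is a twin of $p_1$ or of $p_2$.
\end{lemma}

\startproof
Suppose not, and let $d=d^{10}$. Then $d_3,d_4\le0$. By Lemma \ref{psd},
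$d_2=t_{12}-t_{02}>0$ and $(d_3,d_4)\ne(0,0)$. Exchanging the roles of
$1$ and $2$ gives $t_{12}>t_{01}$.

We compare $N^{10}$, with indices in the order $(2,3,4)$, to $N^{12}$,
with indices in the order $(0,3,4)$.
\begin{itemize}
\item The entries in position $(3,4)$ agree.
\item For $j=3,4$ we have $N^{12}_{0j}=\omega_{0j}\ge\omega_{2j}=N^{10}_{2j}$,
while $d_2d_j\le0$.
\item For $j=3,4$ we have $N^{12}_{jj}<N^{10}_{jj}$, because $D_{12}<D_{01}$ and
$\omega[t_{1j},t_{2j}]\le\omega[t_{1j},t_{0j}]$.
\end{itemize}
We claim that also $N^{12}_{00}\le N^{10}_{22}$. Granting this, the vector
$(d_2,d_3,d_4)$ satisfies $d^TN^{12}d<d^TN^{10}d=0$,
which contradicts Lemma \ref{psd}.

Set $U=\omega[t_{12},t_{02}]$ and $V=\omega[t_{01},t_{02}]$. The claim is that
\begin{equation}\label{claim}
\lambda_0-\lambda_2\le D_{01}U-D_{12}V .
\end{equation}
Add the cases $j=0$ and $j=2$ of (\ref{force}), and take the inner product with
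$p_0-p_2$. The result is
\begin{equation}\label{lambdas}
D_{02}(\lambda_0-\lambda_2)=\sum_{j=1,3,4}(\omega_{0j}+\omega_{2j})(t_{2j}-t_{0j})
\le(\omega_{01}+\omega_{12})(t_{12}-t_{01}).
\end{equation}
Now we use the identity
$$(1-t')\,\omega[t,t']=g[t,t']+\omega(t).$$
Since $g$ is nondecreasing, it gives $D_{02}U\ge\omega_{12}$ and
$D_{02}V\ge\omega_{01}$. Since $g$ is convex, it gives
$$D_{12}U=g[t_{02},t_{12}]+\omega_{02}\ge g[t_{02},t_{01}]+\omega_{02}=D_{01}V.$$
Therefore
\begin{align*}
D_{01}U-D_{12}V&=(t_{12}-t_{01})(U+V)+(D_{12}U-D_{01}V)\\
&\ge(t_{12}-t_{01})(\omega_{01}+\omega_{12})/D_{02}.
\end{align*}
Together with (\ref{lambdas}), this proves (\ref{claim}).
\endproof

\subsection{The End of the Proof}

Suppose $P$ has no twins. By Lemma \ref{compare}, no point is a nearest
neighbor of two different points. Every point has at least one nearest
neighbor. By counting, each point $p$ has exactly one, say $\pi(p)$, and
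$\pi$ is a permutation. The distance $\|p-\pi(p)\|$ does not increase along
a cycle of $\pi$, so it is constant along the cycle. Hence $p$ is the nearest
neighbor of $\pi(p)$. Thus $\pi$ is an involution of a $5$-element set
without fixed points, which is impossible.

So we may label the points so that $p_3,p_4$ are twins. Among the other
three points, one which is nearest to $p_3$ is also nearest to $p_4$.
By Lemma \ref{compare}, two of those three points are twins. Call them $p_1,p_2$.

The vectors $p_1-p_2$, $p_3-p_4$ and $p_0$ are mutually perpendicular.
The vectors $p_1+p_2$ and $p_3+p_4$ are perpendicular to the first two of these,
and so they are multiples of $p_0$. Hence $P=P(x,y)$, with
$t_{01}=-x$ and $t_{03}=-y$. We may assume $x\le y$.

Suppose $x<0$. Then $t_{01}=-x>xy=t_{13}$. So, among $p_0,p_3,p_4$, the point
$p_0$ is strictly the nearest to both $p_1$ and $p_2$. Lemma \ref{compare}
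makes $p_0$ a twin of $p_3$ or $p_4$, which forces $t_{01}=t_{13}$.
This contradiction proves Theorem \ref{symmetry}.

\section{Basic Estimates}

\subsection{Functions of One Variable}

For $t\in(0,1/2)$, define
$$\epsilon=1-2t;\qquad \ell=-\log(1-\epsilon);\qquad \delta=\log(1+\epsilon);
\qquad \eta=\ell+n\delta .$$
Then $\mu=e^{-\eta}$ and $\nu=1/(e^\eta-1)$. We use the function
$$B(r)=\frac{r}{e^r-1},$$
which is convex and decreasing, with $B(0)=1$. Finally, define
$\Theta=\dot\kappa-\kappa$. From $\dot\nu=(1+\nu)\kappa$ and
$\dot\beta=\beta(1+\beta)$ we get
\begin{align}
\Theta&=\nu\big((1+\nu)(1+n\beta)^2+n\beta(1+\beta)-(1+n\beta)\big)\label{theta1}\\
&=\nu A+\kappa^2;\qquad A=n\beta\big(2+(n+1)\beta\big).\label{theta2}
\end{align}

\begin{lemma}\label{onevar}
The following holds for $n\ge1$.
\begin{enumerate}
\item $\kappa/t-2/(1-2t)$ is nonincreasing in $t$, and tends to $2^{1-n}-2$ as $t\to0$.
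\item For fixed $t$, $\kappa$ is a convex function of $n$.
\item $\ell\kappa\le B(\eta)$, and $G\ell\le\epsilon/3$, and
$(n-1)G\ell\le(\eta-2\epsilon)/(3-\epsilon)$.
\item If $\eta\ge2$, then $\ell^2\Theta\le B(\eta)\,(B(\eta)+\eta-\ell)$.
\item $\Theta$ and $\dot\Theta/t^2$ are increasing in $t$. For $n\ge7$,
$\Theta$ is nonincreasing in $n$ when $t\le0.3$, and $\dot\Theta$ is
nonincreasing in $n$ when $t\le3/16$.
\end{enumerate}
\end{lemma}

\startproof
(1) The function in question is $-\frac{d}{dt}\log(\chi/\epsilon)$. The formula
$$\frac\chi\epsilon=(1+\epsilon)^{-n}+n\int_0^1(1+r\epsilon)^{-n-1}\,dr$$
shows that $\chi/\epsilon$ is log-convex. The limit is immediate.

(2) As a function of $\ell$, we have $\delta=\log(2-e^{-\ell})$. This vanishes
at $\ell=0$, and its first two derivatives are $\beta$ and $-\beta(1+\beta)$.
Since $\beta$ decreases as $\ell$ increases, Taylor's theorem gives
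\begin{equation}\label{taylor}
\delta-\beta\ell\ge\beta(1+\beta)\ell^2/2>0 .
\end{equation}
Now $\eta$ is affine in $n$, and
$$\kappa=\frac\beta\delta\,B(\eta)+\Big(1-\frac{\beta\ell}\delta\Big)\frac1{e^\eta-1}$$
is a positive combination of convex functions of $\eta$.

(3) Let $X=\ell(1+n\beta)$. By (\ref{taylor}), $X\le\eta$, and so
$\ell\kappa=\nu X\le B(\eta)$. Next, $G=(1-\epsilon)/(3-\epsilon)$ and
$(1-\epsilon)\ell\le\epsilon-\epsilon^2/2\le\delta$. Hence $G\ell\le\epsilon/3$
and $G\ell\le\delta/(3-\epsilon)$. Since $\ell+\delta\ge2\epsilon$, we have
$(n-1)\delta\le\eta-2\epsilon$.

(4) By (\ref{theta1}) and (\ref{taylor}),
$$\ell^2\Theta\le\nu\big((1+\nu)X^2+2(\eta-X)-\ell X\big).$$
Replacing $X$ by $\eta$ changes the right side by
$\nu(\eta-X)\big((1+\nu)(\eta+X)-2-\ell\big)$. This is nonnegative, because
$\eta\ge2$ and $\ell\le X\le\eta$. After the replacement, the right side is the stated bound.

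(5) Let $\phi=-\log\chi=\sum_{k\ge1}\mu^k/k$. Its power series in $t$ has
nonnegative coefficients. We have $\Theta=t^2\phi''$ and
$\dot\Theta=2t^2\phi''+t^3\phi'''$, which gives the first statement.
The $j$th derivative of $\mu^k$ is $e^{-nk\delta}$ times a polynomial in $n$
of degree at most $j$, with nonnegative coefficients. Such a product is
nonincreasing in $n$ when $\delta\ge j/n$. It remains to note that
$\log1.4>2/7$ and $\log1.625>3/7$.
\endproof

\subsection{Estimates along the Valley}

\begin{lemma}\label{hbounds}
We have $h>1.05/\max(n,7)$. If $n\ge6$, then $h<0.17$.
\end{lemma}

\startproof
The function $(1-t)^n-2t(1+2^{-n})$ is decreasing in $t$, so it is enough to find its
sign at the stated points. For $n\le7$ we need $0.85^{-n}+1.7^{-n}<10/3$.
This holds at $n=1$ and $n=7$, and the left side is convex in $n$. For $n\ge7$,
$$(1-1.05/n)^n\ge0.85^7>0.32>(2.1/n)(1+2^{-n}).$$
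The upper bound follows from $0.83^6<0.34$.
\endproof

From now on, $(x,y)$ is a point of the valley. The functions
$\epsilon,\ell,\delta,\eta,G,\kappa,\Theta$ are evaluated at $y$ unless another
argument is shown. Define
$$z=\frac{x(1+y)}{1-w},\qquad\mbox{so that}\qquad 1+z=\frac{1+x}{1-w}.$$
Equation (\ref{valley}) and the definitions of $L$ and $a$ become
\begin{equation}\label{zform}
\frac1{2y}=(1+\nu(x))(1+z)^n;\qquad L=nzG;\qquad
a=\frac{nz}{1+x}+\nu(x)\big(1+n\beta(x)\big).
\end{equation}
Since $x\le y$, we have $z\ge\beta(x)$, or equivalently $(1-x)(1+z)\ge1$.
Also $\nu(x)=\mu(x)/(2y(1+z)^n)$. These facts and (\ref{zform}) give
\begin{equation}\label{nubound}
\nu(x)\le2^{-n}x/y;\qquad 2y(1+nx)\le1;\qquad L\le ya .
\end{equation}

\begin{lemma}\label{sigma}
The following holds along the valley.
\begin{enumerate}
\item For $n\ge1$, we have $\sigma>2y/(1-2y)$.
\item For $n\ge3$, we have $\sigma\ge1/\ell+G-(\frac12+2^{-n})/n$.
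\item For $n\ge6$, we have $\sigma>1/\ell+G$, and $a<\ell$, and $L<0.184$.
\end{enumerate}
\end{lemma}

\startproof
In this proof $\nu$ means $\nu(x)$. By (\ref{zform}),
$$a\le nz+\nu(1+nz)\le(1+\nu)(1+z)^n-1=(1-2y)/(2y).$$
Since $\sigma>1/a$, this proves Statement 1.

Now let $n\ge3$, and set
$$S=nz+\nu;\qquad \theta=\nu/z;\qquad \gamma=\frac{2^{-n}}{y(1-y)}.$$
By Lemma \ref{hbounds}, $y(1-y)>0.1275$ for $n\le7$, and $y(1-y)>0.89/n$
for $n\ge7$. So $\gamma<1$, and $\gamma<1/8$ when $n\ge6$. By (\ref{nubound}),
$$\theta\le\frac{2^{-n}}{y(1+y)}\le\gamma\,\frac{1-x}{1+x}.$$
Consequently
\begin{equation}\label{Sa}
S-a=nxz\Big(\frac1{1+x}-\frac\theta{1-x}\Big)\ge\frac{nxz}{1+x}(1-\gamma)>0,
\end{equation}
\begin{equation}\label{La}
\frac La\ge\frac LS=\frac{nG}{n+\theta}\ge G-\frac{G\theta}n\ge G-\frac{2^{-n}}n .
\end{equation}
We have $\ell=n\log(1+z)+\log(1+\nu)$ and $\nu\le z$. The inequality
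$\log(1+r)\ge r/(1+r/2)$ gives $\ell\ge S/(1+z/2)$, and hence
\begin{equation}\label{Sl}
\frac1S\ge\frac1\ell-\frac1{2n}.
\end{equation}
Since $\sigma=1/a+L/a$, Statement 2 follows from (\ref{Sa})--(\ref{Sl}).

Let $n\ge6$. Then $x<0.17$, and (\ref{nubound}) gives $G(y)\le1/(3+12x)$. Thus
$$\frac{x}{z(1+x)}=1-G(x)-G(y)\ge1-x-\frac1{3+12x}>0.63 .$$
For the last step, use concavity and check $x=0$ and $x=0.17$.
Now (\ref{Sa}) and $\theta<1/8$ give
$$\frac1a-\frac1S\ge\frac{S-a}{S^2}\ge\frac{0.63\,n(1-\gamma)}{(n+\theta)^2}
\ge\frac{0.63}{n}\cdot\frac78\cdot\Big(\frac{48}{49}\Big)^2>\frac{0.52}n .$$
By (\ref{Sl}), $1/a>1/\ell+0.02/n$. As $2^{-n}<0.02$, adding (\ref{La}) gives
$\sigma>1/\ell+G$. Finally, $L\le ya<y\ell\le1/(2e)<0.184$.
\endproof

\section{Small Exponents}\label{small}

Here we prove Lemma \ref{unstable}. Suppose that $(x,y)$ is a stable point of
the valley. Since $b\ge a$ and $ab\ge M^2$, we have $b\ge M$. Thus
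$\xi(y)\ge1$, and so $\xi(y)\ge b/M\ge M/a$. In short,
\begin{equation}\label{stab}
\xi(y)\ge\max(1,\sigma).
\end{equation}

\subsection{The Range $1\le n\le3$}

This range includes the Coulomb potential.
The value $\xi(1/4)$ is $13/15$ when $n=1$, and $109/115$ when $n=3$.
By Lemma \ref{onevar}(2), $\xi(1/4)<1$ for all $n\in[1,3]$.
So (\ref{stab}) forces $y>1/4$.

By Lemma \ref{onevar}(1), the function $\xi(t)/t-2/(1-2t)$ is decreasing.
We have just seen that it is negative at $t=1/4$. Using Lemma \ref{sigma}(1), we get
$$\xi(y)<\frac{2y}{1-2y}<\sigma,$$
contrary to (\ref{stab}).

\subsection{The Range $3\le n\le7$}

Now $y>0.15$, by Lemma \ref{hbounds}. Keeping $y$ fixed, define
$$m_n=1/\ell+G-\xi(y)=1/\ell-(n-1)G-\kappa .$$
This is a concave function of $n$. We will show that
\begin{equation}\label{m37}
m_3>0.4;\qquad m_7>0 .
\end{equation}
It follows that $m_n>(7-n)/10$ on $[3,7]$. On the other hand,
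(\ref{stab}) and Lemma \ref{sigma} give $m_n\le(\frac12+2^{-n})/n$,
and $m_n<0$ if $n\ge6$. This is a contradiction. Indeed, the convex function
$(\frac12+2^{-n})/n$ is less than $(7-n)/10$ at $n=3$ and $n=6$, and hence in between.

It remains to prove (\ref{m37}). For $n=3$, Lemma \ref{onevar}(1) gives
$\kappa\le2y/(1-2y)-7y/4$. Also $2G<7y/4$, because $y>0.15$. Hence
$$m_3>\frac1\ell-\frac{2y}{1-2y}=\frac{1-B(\ell)}\ell .$$
Since $B$ is convex, the right side increases with $y$. At $y=0.15$
it equals $1/\log(10/3)-3/7>0.4$.

For $n=7$ we must show that $6G\ell+\ell\kappa<1$. Suppose first that $y\ge0.3$,
so that $\epsilon\le0.4$. Then $\delta\ge5\epsilon/6$, and so
$\eta\ge2\epsilon+6\delta\ge7\epsilon$. By Lemma \ref{onevar}(3),
$$6G\ell+\ell\kappa\le2\epsilon+B(7\epsilon).$$
The right side is convex in $\epsilon$. It equals $1$ at $\epsilon=0$, and it is less
than $0.99$ at $\epsilon=0.4$. So it is less than $1$ on $(0,0.4]$.

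Suppose that $0.15<y\le0.3$. We use three facts.
\begin{itemize}
\item $\ell\kappa$ is increasing on this interval, because
$\dot\kappa/\kappa\ge1+7\beta>2>1/\ell$.
\item $G\ell<0.158$, because the maximum of $y(\ell-0.158)$ is $e^{-1.158}/2<0.158$.
\item $G\ell$ is decreasing for $y\ge0.2$, because there $\ell<1+y$.
\end{itemize}
With the values in \S\ref{numbers}, these give the following upper bounds.
\begin{center}
\begin{tabular}{c|c|c}
$y$ & $6G\ell$ & $\ell\kappa$\\ \hline
$[0.15,0.2]$ & $0.948$ & $0.039$\\
$[0.2,0.25]$ & $0.917$ & $0.070$\\
$[0.25,0.3]$ & $0.832$ & $0.124$
\end{tabular}
\end{center}
Each row sums to less than $1$. This proves (\ref{m37}) and Lemma \ref{unstable}.

\section{Large Exponents}\label{large}

Here we prove Lemma \ref{crossing}. We assume that $n\ge7$, that $y>h$,
and that $T(y)=0$.

\subsection{A Formula for the Derivative}

Since $ab=M^2$ and $b>a$, we have $b=M\sigma$ and $\sigma>1$.
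Set $\tau=\sigma-1$. Then
\begin{equation}\label{xis}
\xi(y)=\sigma+L\tau;\qquad \sigma\,\xi(x)=1-L\tau .
\end{equation}
By (\ref{slope}), the derivatives of $L$, $a$ and $b$ along the valley,
with respect to $\log y$, are
$$\dot L=-\frac{L\tau}{1-w};\qquad \dot a=-\sigma\dot\xi(x)+\dot L;\qquad
\dot b=\dot\xi(y)+\dot L .$$
Hence
$$\dot T=2\sigma\dot L-\sigma^2\dot a-\dot b
=\sigma^3\dot\xi(x)-\dot\xi(y)+\frac{L\tau^3}{1-w}.$$
Introduce the function of one variable
$$J=\xi-\dot\xi=nG^2-\Theta .$$
From (\ref{xis}) we find $\sigma^3\xi(x)-\xi(y)+L\tau^3=(1-2L)\sigma\tau$. Therefore
\begin{equation}\label{Tdot}
\dot T\ge(1-2L)\sigma\tau+J(y)-\sigma^3J(x).
\end{equation}
By (\ref{xis}) and Lemma \ref{sigma}(3), we also have
\begin{equation}\label{Jx}
J(x)\le\frac{\xi(x)^2}n\le\frac1{n\sigma^2};\qquad 1-2L>0.63;\qquad
\sigma>\frac1\ell+G .
\end{equation}
We show that the right side of (\ref{Tdot}) is positive in three cases.

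\subsection{The Case $y\le3/16$}

We claim that $J+\xi/12$ is increasing on $(0,3/16]$. Since $\dot G=G/(1+t)$
and $\dot\kappa>0$, it suffices to show that
\begin{equation}\label{mono}
\dot\Theta(t)<n\Big(2G(t)+\frac1{12}\Big)\frac{G(t)}{1+t}.
\end{equation}
Divide both sides by $t^2$. The right side is then decreasing in $t$ and
increasing in $n$. By Lemma \ref{onevar}(5), it is enough to check $t=3/16$ and $n=7$.
There the left side of (\ref{mono}) is less than $0.361$ and the right side exceeds
$0.371$. See \S\ref{numbers}. This proves the claim.

The claim gives
$$J(x)-J(y)\le\frac{\xi(y)-\xi(x)}{12}=\frac{M(\sigma-1/\sigma)}{12}
\le\frac{M\tau}6<0.198\,\tau .$$
By (\ref{Jx}),
$$(\sigma^3-1)J(x)\le\frac{\sigma^3-1}{7\sigma^2}\le\frac{3\tau}7<0.429\,\tau .$$
So (\ref{Tdot}) gives $\dot T>(0.63-0.198-0.429)\tau>0$.

\subsection{The Case $3/16\le y\le0.3$}

Let $\Theta_7$ denote the function $\Theta$ for $n=7$. Define
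\begin{equation}\label{Hdef}
H(y)=0.63\,\sigma_0(\sigma_0-1)-\frac{\sigma_0}7+7G^2;\qquad
\sigma_0=\frac1\ell+G .
\end{equation}
On our interval, $\sigma_0$ is increasing and greater than $1$. The function
$0.63\,r(r-1)-r/7$ increases for $r\ge1$. So (\ref{Tdot}), (\ref{Jx}) and
Lemma \ref{onevar}(5) give
$$\dot T\ge H(y)-\Theta_7(y),$$
where both $H$ and $\Theta_7$ are increasing. The values in \S\ref{numbers} show that
\begin{align*}
\Theta_7(0.21)&<0.137<H(3/16); &\Theta_7(0.24)&<0.28<H(0.21);\\
\Theta_7(3/11)&<0.57<H(0.24); &\Theta_7(0.3)&<1.05<H(3/11).
\end{align*}
Hence $\dot T>0$.

\subsection{The Case $y\ge0.3$}

Now $\ell<0.511$ and $\sigma>2.18$. We first bound $\eta$ from below.
We have $\xi(y)>\sigma>1/\ell+G$, so that $(n-1)G\ell+\ell\kappa>1$.
By Lemma \ref{onevar}(3),
\begin{equation}\label{etabound}
\frac{\eta-2\epsilon}{3-\epsilon}+B(\eta)>1 .
\end{equation}
The left side is convex in $\eta$, and it is nonincreasing in $\epsilon$ when $\eta\le6$.
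For $\epsilon=0$, it is at most $1$ at $\eta=0$ and at $\eta=2$.
For $\epsilon=0.2$, it is less than $1$ at $\eta=0$ and at $\eta=2.6$.
We conclude that $\eta>2$ always. Moreover $\eta>2.6$ when $\ell\ge1/4$,
since then $\epsilon>0.2$.

Next we show that
\begin{equation}\label{Thetabound}
\ell^2\Theta+\ell<1 .
\end{equation}
We use Lemma \ref{onevar}(4), writing $B=B(\eta)$. If $\ell\le1/4$, then
$$\ell^2\Theta+\ell\le B(B+\eta)+\frac14=\frac{(\eta/2)^2}{\sinh^2(\eta/2)}+\frac14
\le\frac1{\sinh^21}+\frac14<1.$$
If $\ell\ge1/4$, then
$$\ell^2\Theta+\ell\le B(B+\eta-0.511)+0.511 .$$
The right side is decreasing for $\eta\ge2.6$, because the logarithmic derivative
of $(\eta-0.511)B$ is less than $1/(\eta-0.511)+1/\eta-1<0$.
At $\eta=2.6$ the right side is less than $0.991$. This proves (\ref{Thetabound}).

By Lemma \ref{onevar}(3), $\kappa\le B(2)/\ell<0.314\,\sigma$. Hence
$nG=\xi(y)-\kappa>0.686\,\sigma$. Since $\sigma>2.18$, we get $(nG)^2>\sigma$.
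By (\ref{Jx}), $nG^2>\sigma/n\ge\sigma^3J(x)$. So (\ref{Tdot}) gives
$$\dot T>(1-2L)\sigma\tau-\Theta .$$
By (\ref{nubound}) we have $y(2+3x)\le1$. With (\ref{zform}), this gives
$3L\le nz/(1+x)\le a$. Therefore
$$a^2(1-2L)\sigma\tau=(1-2L)(1+L)(1+L-a)
=1-a+L\big(a(1+2L)-L(3+2L)\big)$$
is at least $1-a$. Finally, $a<\ell<1$, and so
$$(1-2L)\sigma\tau\ge\frac{1-a}{a^2}>\frac{1-\ell}{\ell^2}>\Theta .$$
Thus $\dot T>0$. The proofs of Lemma \ref{crossing} and Theorem \ref{local}
are complete.

\section{The Phase Transition}\label{transition}

\subsection{Proof of Theorem \ref{main}}

Let $q=s/2=n-1>0$. We scale the $s$-energy so that it is $\sum_{i<j}D_{ij}^{-q}$.
The energy of $P(u,u)$ is
$$F(q,u)=4(1+u)^{-q}+4(1-u^2)^{-q}+2(2-2u^2)^{-q}.$$
This is convex in $u$, and by (\ref{hdef}) it is minimized at $u=h$.
The energy of $\Pi_s$ minus the energy of the TBP is
$$\Delta(q)=F(q,h)-6-3(2/3)^q-2^{-q}.$$
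Theorem \ref{local} gives $\Delta>0$ on $(0,6]$. Also $\Delta(8)<0$, because
$$F(8,0.14)<6.10<6.12<6+3(2/3)^8+2^{-8}.$$
So Theorem \ref{main} follows from Theorem \ref{local} and the next lemma.

\begin{lemma}
$\Delta'(q)<0$ for all $q\ge6$.
\end{lemma}

\startproof
The number $h$ depends smoothly on $q$, and $\partial_uF(q,h)=0$. Hence
\begin{align*}
\Delta'(q)={}&-4(1+h)^{-q}\log(1+h)-4(1-h^2)^{-q}\log(1-h^2)\\
&-2(2-2h^2)^{-q}\log(2-2h^2)+2^{-q}\log2\\
&+3(2/3)^q\log(3/2).
\end{align*}
By Lemma \ref{hbounds}, $1.05/n<h<0.17$. The second line is negative,
since $1.9<2-2h^2<2$.

Let $W=(1-h^2)^{-n}$. By (\ref{hdef}), $(1+h)^{-n}\ge2hW$. We also have
$$(1+h)\log(1+h)\ge h+\frac{h^2}2-\frac{h^3}6\ge h(1+0.45h);\qquad
-(1-h^2)\log(1-h^2)\le h^2 .$$
So the first line is at most $-4h^2W(1+0.9h)$. Using $W\ge1+nh^2$ and
$h>1.05/n$, we get
$$\Delta'(q)<-\frac{4.41\,(n+2)}{n^3}+1.22\,(2/3)^{n-1}.$$
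At $n=7$, the right side is less than $-0.115+0.108<0$. It stays negative
for $n\ge7$, because $n^3(2/3)^n/(n+2)$ is decreasing there.
\endproof

\subsection{Proof of Theorem \ref{counter}}\label{sum}

Let $K=20000$, and take
$$f(t)=(1-t)^{-K}+2(1-t)^{-20}.$$
In terms of distance, this is a positive combination of $r^{-2K}$ and $r^{-40}$.

The TBP has $6$ perpendicular pairs, so its energy exceeds $6f(0)=18$.
Consider a square pyramid $P(u,u)$. If $|u|\ge0.01$, the $4$ edges of the base
contribute more than $4e^2>18$. If $|u|\le0.01$, they contribute at least $12$,
and the $4$ edges at the apex contribute at least $8(1.01)^{-20}>6$.
So every square pyramid has energy greater than $18$.

Now consider $P(x,1/3)$ with $x=0.3/K$. Its ten inner products are
$-x$ (twice), $x/3$ (four times), $-1/3$ (twice), $-7/9$ and $2x^2-1$.
The first term of $f$ contributes less than
$2e^{-0.3}+4e^{0.1}+0.001<5.91$. The second contributes less than
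$2(6.001+2(3/4)^{20}+0.001)<12.02$. The total is less than $18$, which proves
Theorem \ref{counter}.

\medskip\noindent
{\bf Remark:} This $f$ is admissible. So its minimizers still have two
planes of symmetry, by Theorem \ref{symmetry}.

\section{Numerical Values}\label{numbers}

The following table is for $n=7$. It comes from
$\nu=2t/((2-2t)^7-2t)$, $\kappa=\nu(1+7\beta)$, (\ref{theta2}) and (\ref{Hdef}).
Each entry is correct to within one unit in its last place.
\begin{center}
\begin{tabular}{c|c|c|c|c|c|c}
$t$ & $(2-2t)^7$ & $\nu$ & $\kappa$ & $\Theta$ & $\ell$ & $H$\\ \hline
$3/16$ & $29.921$ & $0.01269$ & $0.0332$ & $0.0800$ & $0.9808$ & $0.1379$\\
$0.2$  & $26.844$ & $0.01513$ & $0.0416$ & $0.1076$ & $0.9163$ & $0.2192$\\
$0.21$ & $24.581$ & $0.01738$ & $0.0497$ & $0.1360$ & $0.8675$ & $0.2940$\\
$0.24$ & $18.746$ & $0.02628$ & $0.0844$ & $0.2700$ & $0.7340$ & $0.5850$\\
$0.25$ & $17.086$ & $0.03015$ & $0.1005$ & $0.3384$ & $0.6931$ & $0.7105$\\
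$3/11$ & $13.775$ & $0.04123$ & $0.1495$ & $0.5635$ & $0.6061$ & $1.0699$\\
$0.3$  & $10.541$ & $0.06035$ & $0.2414$ & $1.0412$ & $0.5108$ & $1.6986$
\end{tabular}
\end{center}

For (\ref{mono}), we differentiate (\ref{theta2}) to get
$$\dot\Theta=(1+\nu)\kappa A+2n\nu\beta(1+\beta)\big(1+(n+1)\beta\big)
+2\kappa(\kappa+\Theta).$$
At $n=7$ and $t=3/16$, the three terms are less than $0.2089$, $0.1437$ and $0.0076$.
The right side of (\ref{mono}) is
$7\cdot\frac{91}{228}\cdot\frac{48}{361}>0.371$.

We also used the values
$$B(2)=0.31303\ldots;\qquad B(2.6)=0.20860\ldots;$$
$$B(2.8)=0.18129\ldots;\qquad 1/\sinh^21=0.72406\ldots$$

\section{References}

\noindent[{\bf BC}] P. Birtea and D. Com\u{a}nescu,
{\it Newton algorithm on constraint manifolds and the 5-electron Thomson problem\/},
arXiv:1601.04828.

\medskip\noindent[{\bf BHS}] A. V. Bondarenko, D. P. Hardin and E. B. Saff,
{\it Mesh ratios for best-packing and limits of minimal energy configurations\/},
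arXiv:1212.6211.

\medskip\noindent[{\bf C}] R. Connelly, {\it Rigidity and energy\/},
Invent. Math. {\bf 66} (1982) 11--33.

\medskip\noindent[{\bf DLT}] P. D. Dragnev, D. A. Legg and D. W. Townsend,
{\it Discrete logarithmic energy on the sphere\/},
Pacific J. Math. {\bf 207} (2002) 345--358.

\medskip\noindent[{\bf DM}] P. D. Dragnev and O. R. Musin,
{\it Log-optimal $(d+2)$-configurations in $d$-dimensions\/}, arXiv:1909.09909.

\medskip\noindent[{\bf HS}] X. Hou and J. Shao,
{\it Spherical distribution of 5 points with maximal distance sum\/}, arXiv:0906.0937.

\medskip\noindent[{\bf KLT}] L. Kryvonos, L. Liehr and M. A. Taylor,
{\it Energy minimization for eight points on the sphere\/}, arXiv:2609.22077.

\medskip\noindent[{\bf L}] D. de Laat,
{\it Moment methods in energy minimization: new bounds for Riesz minimal energy problems\/},
arXiv:1610.04905.

\medskip\noindent[{\bf MKS}] T. W. Melnyk, O. Knop and W. R. Smith,
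{\it Extremal arrangements of points and unit charges on a sphere: equilibrium
configurations revisited\/}, Canad. J. Chem. {\bf 55} (1977) 1745--1761.

\medskip\noindent[{\bf S1}] R. E. Schwartz,
{\it The five-electron case of Thomson's problem\/},
Exp. Math. {\bf 22} (2013) 157--186; arXiv:1001.3702.

\medskip\noindent[{\bf S2}] R. E. Schwartz,
{\it The phase transition in 5 point energy minimization\/}, arXiv:1610.03303.

\medskip\noindent[{\bf S3}] R. E. Schwartz,
{\it Divide and conquer: a distributed approach to five point energy minimization\/},
arXiv:2301.05090.

\medskip\noindent[{\bf Th}] J. J. Thomson, {\it On the structure of the atom\/},
Philos. Mag. (6) {\bf 7} (1904) 237--265.

\medskip\noindent[{\bf Tu}] A. Tumanov,
{\it Minimal biquadratic energy of five particles on a 2-sphere\/},
Indiana Univ. Math. J. {\bf 62} (2013) 1717--1731.

\end{document}
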